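\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\br}{\boldsymbol r}
\newcommand{\bn}{\boldsymbol\nu}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\Per}{\operatorname{Per}_s}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1: #2.}}

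\title{Shape Holomorphy of the Nonlocal Mean Curvature\\
with Applications to the Uniqueness of Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nonlocal minimal surfaces of any order $s\in(0,1)$ in $\R^n$,
$n\ge2$. Their rescalings about a point converge to cones along
subsequences. Our main result is that the limit does not depend on the
subsequence as soon as one limit is smooth away from its vertex. The same
holds at infinity, and the convergence has a logarithmic rate in every
$C^k$-norm. This is the nonlocal counterpart of Simon's uniqueness theorem.
It covers minimizers as well as stationary surfaces that are of class $C^2$
away from the point, and the cone need not be stable or integrable.
For the proof, we write the nonlocal mean curvature of a cone as a singular
boundary integral over its cross-section and extend this integral
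holomorphically to complex deformations. This yields a
{\L}ojasiewicz--Simon inequality, which we couple to the monotonicity
formula.

As applications, we show that in the first dimension in which minimizers
can be singular all their tangent cones are unique and only finitely many
densities occur, and we remove the hypothesis on the cone in the plane.
\end{abstract}

\section{Introduction}
The subject of this article is the asymptotic shape of critical points of
the fractional perimeter
\begin{equation}\label{eq:per}
 \Per(E;O)=\iint_{(E\times E^c)\setminus(O^c\times O^c)}
 \frac{\dd x\dd y}{|x-y|^{n+s}},\qquad s\in(0,1),
\end{equation}
where $E\subset\R^n$ is measurable and $O\subset\R^n$ is open. Their
boundaries are called nonlocal minimal surfaces. At smooth points they
satisfy $H_E=0$, where
\begin{equation}\label{eq:nmc}
 H_E(x)=\mathrm{p.v.}\int_{\R^n}
 \frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\dd y,\qquad x\in\partial E,
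\end{equation}
is the nonlocal mean curvature.

Singular points and ends of such surfaces are studied through the
rescalings $E/r$ as $r\to0$ or $r\to\infty$. A monotonicity formula shows
that subsequences converge to cones, the \emph{tangent cones} of $E$. It does
not exclude that $E/r$ drifts forever through a family of cones, for
instance by rotating ever more slowly. Whether the tangent cone is unique is
therefore the first question about the structure of a singularity.

For classical minimal surfaces, Simon \cite{Sim83} proved uniqueness when one
tangent cone has multiplicity one and a smooth cross-section. His proof uses
that the area of a cross-section is an analytic functional, and that the
cross-sections solve a second order evolution equation in $t=\log r$. For
\eqref{eq:per}, analyticity is a statement about the shape dependence of a
singular integral. Moreover, all scales interact, so there is no such
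evolution equation. We treat the first difficulty by the method that D\"olz
and Henr\'iquez \cite{DH} developed for uncertainty quantification, and the
second by two estimates for the Caffarelli--Silvestre extension.

\subsection{Previous Work}
Caffarelli, Roquejoffre and Savin \cite{CRS} introduced minimizers of
\eqref{eq:per} and proved the monotonicity formula, the existence of tangent
cones, and regularity near flat points. Higher regularity is due to Barrios,
Figalli and Valdinoci \cite{BFV}. Minimizing cones are flat if $n=2$
\cite{SV}, or if $n\le7$ and $s$ is close to one \cite{CV}. For generic
regularity see \cite{DFV}. Millot, Sire and Wang \cite{MSW} extended
monotonicity and compactness to stationary sets, and the recent preprint
\cite{Flat} proves smoothness and uniqueness of the tangent cone for
stationary sets at points with a tangent half-space. Singular stationary
cones with smooth cross-section exist for every $s$. The main examples are
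the nonlocal Lawson cones of D\'avila, del Pino and Wei \cite{DPW}, whose
stability is studied further in \cite{GQWZ}. We know of no earlier general
uniqueness theorem for a tangent cone other than a half-space.

In the local theory, Simon's theorem was preceded by the result of Allard
and Almgren \cite{AA} for integrable cones. An approach by epiperimetric
inequalities is given in \cite{ESV}. We borrow the Lyapunov--Schmidt
reduction from Simon \cite{Sim83,Sim96}. From Colding and Minicozzi
\cite{CM} we take a discrete iteration, and the observation that a
{\L}ojasiewicz inequality tolerates a small loss by interpolation.

Cabr\'e, Fall and Weth \cite{CFW} used a boundary integral form of
\eqref{eq:nmc} to prove smooth dependence on perturbations of a cylinder.
D\"olz and Henr\'iquez \cite{DH} proved holomorphic dependence of weakly
singular boundary integral operators on the boundary; see \cite{HDP} for
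later developments. They let the parametrization take complex values, note
that the bilinear squared distance keeps a positive real part, cut off the
singularity, and pass to a uniform limit. Theorem~\ref{thm:hol} below
follows this plan.

\subsection{Contributions}
We prove the following for all $n\ge2$ and $s\in(0,1)$.
\begin{enumerate}
\item The nonlocal mean curvature of a cone is a holomorphic function of its
cross-section, as a map from $C^{1,\beta}$ to $C^{0,\beta-s}$. Every smooth
stationary cross-section satisfies a {\L}ojasiewicz--Simon inequality
(Theorems~\ref{thm:hol} and \ref{thm:LS}).
\item If a minimizer has a tangent cone that is smooth away from the vertex,
at a point or at infinity, then it has no other tangent cone there. The
surface is a graph over this cone, and the rescaled graphs decay like
$|\log r|^{-\lambda}$ in every $C^k$-norm. The same holds for stationary
sets that are $C^2$ in a punctured ball, or outside a ball, and have the
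natural perimeter growth (Theorem~\ref{thm:main}).
\end{enumerate}
The passage from the first statement to the second rests on
Lemmas~\ref{lem:energy} and \ref{lem:curv}. They compare $E$ with the cones
over its cross-sections, with errors that involve only neighbouring scales.

\subsection{Outline}
Section~\ref{sec:prelim} collects the results that we quote and describes
deformations of a cone. Section~\ref{sec:hol} establishes shape holomorphy
and the {\L}ojasiewicz--Simon inequality. Uniqueness of tangent cones is
proved in Section~\ref{sec:cones}, and its consequences are drawn in
Section~\ref{sec:impl}. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
Sets are identified up to null sets, and $\partial E$ consists of the points
all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure. Let
$O$ be open and $\Per(E;O')<\infty$ for all open $O'\Subset O$. We call $E$
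\emph{minimizing} in $O$ if, for every such $O'$, it minimizes
$\Per(\cdot\,;O')$ among the sets that agree with $E$ outside $O'$. We call
it \emph{stationary} in $O$ if the first variation of $\Per(\cdot\,;O')$
vanishes along the flows of all vector fields in $C^1_c(O';\R^n)$.
Minimizing sets are stationary. Finally, $E$ is \emph{of class $C^k$} in $O$
if it is a rotated subgraph of a $C^k$-function near each point of
$\partial E\cap O$.

We fix $\beta\in(s,1)$ and put
\[
 \alpha=\beta-s,\qquad m=n-2,\qquad b=n-s.
\]
The dot product on $\C^n$ is bilinear, and $\mathrm dS$ denotes surface
measure.

\subsection{Holomorphy in Banach Spaces}
A map between complex Banach spaces is holomorphic if it is complex
Fr\'echet differentiable. Such maps have local power series expansions and
satisfy Cauchy's estimates, and uniform limits of holomorphic maps are
holomorphic \cite{Muj}. We also use the following standard criterion.

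\begin{lemma}\label{lem:weak}
Let $\mathcal U$ be open in a complex Banach space and let
$\Sigma\subset\R^n$ be compact. If
$F\colon\mathcal U\to C^{0,\alpha}(\Sigma;\C)$ is bounded and $F(\cdot)(x)$
is holomorphic for each $x\in\Sigma$, then $F$ is holomorphic.
\end{lemma}

\begin{proof}
An equivalent norm of $g\in C^{0,\alpha}$ is the supremum of $|\ell(g)|$
over the functionals $\ell(g)=g(x)$ and
$\ell(g)=(g(x)-g(x'))/|x-x'|^\alpha$. The functions $\ell\circ F$ are
holomorphic and uniformly bounded. At a given point, Cauchy's estimates
bound their derivatives in a direction $h$ by $C\|h\|$ and their first order
Taylor remainders by $C\|h\|^2$, uniformly in $\ell$. Hence the pointwise
derivative is a Fr\'echet derivative in $C^{0,\alpha}$.
\end{proof}

\subsection{Stationary Sets and Their Extensions}
For $g\in L^\infty(\R^n)$ let $U_g(\cdot,z)$, $z>0$, be the convolution of
$g$ with the probability density $cz^s(|x|^2+z^2)^{-(n+s)/2}$. By \cite{CS},
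there is $c_*=c_*(n,s)>0$ such that
\begin{equation}\label{eq:CS}
 \dv(z^{1-s}\nabla U_g)=0\ \text{ for }z>0,\qquad
 -\lim_{z\to0}z^{1-s}\partial_zU_g(x,z)
 =c_*\int_{\R^n}\frac{g(x)-g(y)}{|x-y|^{n+s}}\dd y,
\end{equation}
the limit being locally uniform where $g$ is smooth. We write $U_E$ when
$g=\chi_E$. With $B_r^+(x)$ the upper half ball in $\R^{n+1}$ centred at
$(x,0)$, we set
\[
 \Theta_E(x,r)=r^{-b}\int_{B_r^+(x)}z^{1-s}|\nabla U_E|^2.
\]

\begin{proposition}[{\cite[Sections 7--9]{CRS}, \cite[Sections 2 and 6]{MSW}}]
\label{prop:stat}
Let $E$ be stationary in $O$.
\begin{enumerate}
\item[(i)] If $B_{2r}(x)\Subset O$, then, with $C=C(n,s)$,
\[
 \Theta_E(x,r)\le C\bigl(1+r^{-b}\Per(E;B_{2r}(x))\bigr),\qquad
 r^{-b}\Per(E;B_r(x))\le C\bigl(1+\Theta_E(x,2r)\bigr).
\]
\item[(ii)] The first inner variation of $\int z^{1-s}|\nabla U_E|^2$
vanishes for every $C^1$ vector field that is tangent to $\{z=0\}$ and has
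compact support in $\{z>0\}\cup(O\times\{0\})$.
\item[(iii)] The function $\Theta_E(x,r)$ is nondecreasing in $r$ while
$B_r(x)\Subset O$. If $O=\R^n$ and it is constant, then $E$ is a cone with
vertex $x$. For $x\in O$, every $L^1_\loc$-limit of $(E-x)/r_k$ with
$r_k\to0$ is a cone.
\end{enumerate}
Moreover, the following compactness property holds.
\begin{enumerate}
\item[(iv)] Let $E_k$ be stationary in $O$, let
$\sup_k\Per(E_k;O')<\infty$ for all $O'\Subset O$, and let $E_k\to E$ in
$L^1_\loc(\R^n)$. Then $E$ is stationary in $O$,
$\Theta_{E_k}(x,r)\to\Theta_E(x,r)$ whenever $B_r(x)\Subset O$, and
$\partial E_k\to\partial E$ locally in $O$ in the Hausdorff sense.
\end{enumerate}
\end{proposition}

For $x\in\partial E\cap O$, the \emph{regularity scale} $\varrho_E(x)$ is
the supremum of all $r\le\operatorname{dist}(x,\partial O)$ with the
following property. In suitable orthonormal coordinates centred at $x$, the
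set $E$ agrees in $B_r(x)$ with the subgraph of a $C^2$-function $g$ on
$\{|x'|<r\}$ such that $g(0)=0$, $\nabla g(0)=0$ and $|D^2g|\le1/r$. If
there is no such $r$, then $\varrho_E(x)=0$.

\begin{proposition}[{\cite[Theorem 6.1]{CRS}, \cite{BFV}}]\label{prop:reg}
There are positive constants $\varepsilon_0,c_0,C_k$, depending only on
$n,s,k$, with the following properties.
\begin{enumerate}
\item[(i)] If $E$ is minimizing in $B_r(x)$, $x\in\partial E$, and
$\partial E\cap B_r(x)$ lies within distance $\varepsilon_0r$ of a
hyperplane through $x$, then $\varrho_E(x)\ge c_0r$.
\item[(ii)] If $E$ is stationary and $\varrho_E(x)>r$, then the function $g$
above is smooth and $|D^kg|\le C_kr^{1-k}$ on $\{|x'|\le r/4\}$ for all $k$.
\end{enumerate}
\end{proposition}

Smoothness is stated in \cite[Theorem 1]{BFV} for minimizers. The proof
there uses only the equation $H_E=0$ and iterates Schauder estimates, so it
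gives the uniform bounds above. The next consequence is proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:smooth}
In Proposition~\ref{prop:stat}(iv), suppose that $E$ is of class $C^\infty$
in $O$, and that the sets $E_k$ are all minimizing in $O$ or all of class
$C^2$ in $O$. Then, on compact subsets of $O$ and for large $k$,
$\partial E_k$ is a single normal graph over $\partial E$, and the graph
functions tend to zero with all derivatives.
\end{lemma}

\subsection{Parametrized Cones}
A cone $\cC=\{\rho x:\rho>0,\ x\in\Omega\}$ is \emph{regular} if
$\Omega\subset\Sp^{n-1}$ is a smooth open set. Its boundary $\Sigma$ is then
a closed manifold of dimension $m$, possibly disconnected or empty. Let
$\nu$ be its outer unit normal in $\Sp^{n-1}$. For
$u\in C^{1,\beta}(\Sigma;\C)$ put
\begin{equation}\label{eq:ru}
 \br_u(x)=\cos u(x)\,x+\sin u(x)\,\nu(x),\qquad x\in\Sigma.
\end{equation}
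If $u$ is real and small, then $\br_u(\Sigma)$ bounds a set $\Omega_u$ close
to $\Omega$, and $\cC_u$ denotes the cone over $\Omega_u$. If $n=2$, then
$\Sigma$ is finite, and integrals over $\Sigma$ are sums in which diagonal
terms $y=x$ are omitted.

For unit vectors $x,y$ we have $|x-\rho y|^2=(1-\rho)^2+\rho|x-y|^2$. Radial
integration therefore leads to the kernels
\[
 \kappa_j(q)=\int_0^\infty
 \frac{\rho^{n-j}\dd\rho}{((1-\rho)^2+\rho q)^{(n+s)/2}},
 \qquad \operatorname{Re}q>0,\quad j=1,2,
\]
and to the energy
\begin{equation}\label{eq:F}
 \cF(u)=\int_{\Omega_u}\int_{\Sp^{n-1}\setminus\Omega_u}
 \kappa_1(|x-y|^2)\dd S_y\dd S_x.
\end{equation}

\begin{lemma}\label{lem:kernel}
The kernels are holomorphic, and
$\kappa_j(q)=a_0q^{-(m+1+s)/2}+R_j(q)$ with $a_0>0$. For every $\eta>0$,
\[
 |R_j(q)|+|qR_j'(q)|\le C_\eta|q|^{-(m+s)/2}
 \qquad\text{if }\operatorname{Re}q\ge\eta|q|,\quad 0<|q|\le1/\eta.
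\]
\end{lemma}

\begin{proof}
Holomorphy follows by dominated convergence. Put $w=\rho-1$. The range
$|w|\ge1/2$ contributes $O(1)$. For $|w|\le1/2$ the integrand equals
$(w^2+q)^{-(n+s)/2}(1+O(|w|))$, because $|q|\le|w^2+q|$. The error integrates
to $O(|q|^{-(m+s)/2})$. The integral of the main term over $\R$ is
$a_0q^{-(m+1+s)/2}$ with $a_0=\int_\R(1+w^2)^{-(n+s)/2}\dd w$. Cauchy's
estimate in a larger sector gives the bound for $R_j'$.
\end{proof}

\begin{lemma}\label{lem:first}
Let $u,v\in C^{1,\beta}(\Sigma;\R)$ with $u$ small. Let $\nu_u$ be the outer
normal of $\Omega_u$ and $V$ the normal velocity of
$\partial\Omega_{u+\tau v}$ at $\tau=0$. Then
\begin{gather}
 H_{\cC_u}(x)=\frac2s\int_{\partial\Omega_u}(y-x)\cdot\nu_u(y)\,
 \kappa_2(|x-y|^2)\dd S_y,\qquad x\in\partial\Omega_u,\label{eq:layer}\\
 \frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}\cF(u+\tau v)
 =\int_{\partial\Omega_u}H_{\cC_u}V\dd S.\label{eq:first}
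\end{gather}
\end{lemma}

\begin{proof}
The field $(y-x)|y-x|^{-n-s}$ has divergence $-s|y-x|^{-n-s}$. Apply the
divergence theorem to the parts of $\cC_u$ and of its complement in
$B_R(x)\setminus B_\epsilon(x)$, and subtract. The spheres contribute
$O(R^{-s})$ and $O(\epsilon^{\beta-s})$. Thus
\[
 H_{\cC_u}(x)=\frac2s\int_{\partial\cC_u}
 \frac{(y-x)\cdot\nu_u(y/|y|)}{|x-y|^{n+s}}\dd S_y.
\]
Since $y\cdot\nu_u(y)=0$ on $\partial\Omega_u$, radial integration gives
\eqref{eq:layer}.

Next, replace $\kappa_1$ in \eqref{eq:F} by the continuous kernel
$\min\{\kappa_1,\ell\}$. The transport formula then gives \eqref{eq:first}
with $H_{\cC_u}(x)$ replaced by
\[
 \int_{\Sp^{n-1}}(1-2\chi_{\Omega_u})\min\{\kappa_1,\ell\}\dd S_y
 =2\int_{\Sp^{n-1}}(\chi_{T_x}-\chi_{\Omega_u})\min\{\kappa_1,\ell\}\dd S_y.
\]
Here $T_x$ is the tangent half-space of $\cC_u$ at $x$, and we used the
reflection in $\partial T_x$, which fixes $0$ and $x$. The last integrand is
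supported where $|y\cdot\nu_u(x)|\le C|x-y|^{1+\beta}$. As $\beta>s$, the
integral converges for $\ell\to\infty$, uniformly in $x$ and in small $u$.
Its limit is $2\int_{\R^n}(\chi_{T_x}-\chi_{\cC_u})|x-y|^{-n-s}\dd y
=H_{\cC_u}(x)$. The truncated energies thus converge to $\cF$, and their
$\tau$-derivatives converge uniformly. This proves \eqref{eq:first}.
\end{proof}

\section{Shape Holomorphy of the Nonlocal Mean Curvature}\label{sec:hol}
Formula \eqref{eq:layer} is an operator of double layer type applied to a
constant. In this section we pull it back to $\Sigma$, extend it to complex
parametrizations, and derive the {\L}ojasiewicz--Simon inequality.

\subsection{The Holomorphic Extension}
For $\br\in C^{1,\beta}(\Sigma;\C^n)$ define $\bn_{\br}(y)\in\C^n$ by
\[
 \bn_{\br}(y)\cdot\xi=
 \frac{\det(\xi,\br(y),\partial_{e_1}\br(y),\dots,\partial_{e_m}\br(y))}
      {\det(\nu(y),y,e_1,\dots,e_m)},\qquad \xi\in\C^n,
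\]
where $e_1,\dots,e_m$ is any basis of the tangent space of $\Sigma$ at $y$.
The map $\br\mapsto\bn_{\br}\in C^{0,\beta}$ is a continuous polynomial, and
\begin{equation}\label{eq:orth}
 \bn_{\br}\cdot\br=0,\qquad \bn_{\br}\cdot\partial_e\br=0
 \quad\text{for all tangent vectors }e.
\end{equation}
If $\br$ maps into $\Sp^{n-1}$ and is close to the inclusion $\id$, then
$\bn_{\br}$ is the outer normal of $\br(\Sigma)$ times the Jacobian of $\br$.
We set
\[
 q_{\br}(x,y)=(\br(y)-\br(x))\cdot(\br(y)-\br(x)),\qquad
 N_{\br}(x,y)=(\br(y)-\br(x))\cdot\bn_{\br}(y),
\]
and
\begin{equation}\label{eq:H}
 \sH(\br)(x)=\int_\Sigma\mathsf k_{\br}(x,y)\dd S_y,\qquad
 \mathsf k_{\br}=\frac2s\,N_{\br}\,\kappa_2(q_{\br}).
\end{equation}
By \eqref{eq:layer}, for small real $u$ and diffeomorphisms $\phi$ of
$\Sigma$ close to the identity,
\begin{equation}\label{eq:equiv}
 \sH(\br_u\circ\phi)=H_{\cC_u}\circ\br_u\circ\phi.
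\end{equation}

\begin{theorem}\label{thm:hol}
There is a ball $\mathcal U$ about $\id$ in $C^{1,\beta}(\Sigma;\C^n)$ such
that $\sH\colon\mathcal U\to C^{0,\alpha}(\Sigma;\C)$ is bounded and
holomorphic.
\end{theorem}

\begin{proof}
The proof has three steps. For $m=0$ only the first is needed, since
\eqref{eq:H} is then a finite sum. All constants are uniform in
$\br\in\mathcal U$.

\step{A}{Bounds for the complex kernel}
If $\mathcal U$ is small, then $\br-\id$ has a small Lipschitz constant, so
\[
 \bigl|q_{\br}(x,y)-|x-y|^2\bigr|\le\tfrac12|x-y|^2,\qquad
 |\nabla_xq_{\br}(x,y)|\le C|x-y|.
\]
Thus $q_{\br}$ stays in a sector covered by Lemma~\ref{lem:kernel}, and
$\mathsf k_{\br}(x,y)$ is holomorphic in $\br$ for $x\ne y$. By
\eqref{eq:orth}, the derivative of $N_{\br}$ with respect to $x$ in a unit
tangent direction $e$ is
\[
 -\partial_e\br(x)\cdot(\bn_{\br}(y)-\bn_{\br}(x))=O(|x-y|^\beta).
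\]
Since $N_{\br}(y,y)=0$, we also have $|N_{\br}|\le C|x-y|^{1+\beta}$.
Lemma~\ref{lem:kernel} now gives
\begin{equation}\label{eq:kbounds}
 |\mathsf k_{\br}(x,y)|+|x-y|\,|\nabla_x\mathsf k_{\br}(x,y)|
 \le C|x-y|^{\alpha-m}.
\end{equation}

\step{B}{The H\"older estimate}
By \eqref{eq:kbounds}, $|\sH(\br)|\le C$. Let $x,x'\in\Sigma$ have small
geodesic distance $h$. On $\{|y-x|\le2h\}$ we estimate the two kernels
separately, and elsewhere we integrate the gradient along the geodesic from
$x$ to $x'$. This yields
\[
 |\sH(\br)(x)-\sH(\br)(x')|
 \le C\int_0^{3h}\rho^{\alpha-1}\dd\rho
   +Ch\int_{2h}^\infty\rho^{\alpha-2}\dd\rho\le Ch^\alpha.
\]

\step{C}{Truncation of the singularity}
Restrict the integral in \eqref{eq:H} to $|x-y|>1/\ell$. For fixed $x$ the
result is holomorphic in $\br$, as the integrand is holomorphic and
uniformly bounded. By \eqref{eq:kbounds} it differs from $\sH(\br)(x)$ by at
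most $C\ell^{-\alpha}$. Hence $\sH(\cdot)(x)$ is holomorphic on $\mathcal U$.
Step B and Lemma~\ref{lem:weak} complete the proof.
\end{proof}

For small $u\in C^{1,\beta}(\Sigma;\C)$ we define
\[
 \cM(u)=\bigl(\bn_{\br_u}\cdot(\cos u\,\nu-\sin u\,\id)\bigr)\,\sH(\br_u).
\]

\begin{corollary}\label{cor:M}
The map $\cM\colon C^{1,\beta}\to C^{0,\alpha}$ is holomorphic near zero. On
real functions near zero, $\cF$ is real analytic and
\begin{equation}\label{eq:grad}
 D\cF(u)[v]=\int_\Sigma\cM(u)\,v\dd S.
\end{equation}
Let $I$ be a compact interval and let $u\in C^\infty(I\times\Sigma;\R)$ be
small in $C^2$. Then the $C^k$-norm of $(t,x)\mapsto\cM(u(t))(x)$ is bounded
in terms of $\|u\|_{C^{k+2}}$, for every $k$.
\end{corollary}

\begin{proof}
H\"older spaces are Banach algebras, so $u\mapsto\br_u$ and $\cM$ are
holomorphic. Formula \eqref{eq:grad} is \eqref{eq:first} pulled back to
$\Sigma$. It gives
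$\cF(u)=\cF(0)+\int_0^1\int_\Sigma\cM(\tau u)u\dd S\dd\tau$, which is
analytic.

For the last claim let $\phi_a$, $a\in\R^k$, be the composition of the flows
of $k$ smooth vector fields on $\Sigma$ for the times $a_1,\dots,a_k$. By
\eqref{eq:equiv}, $\sH(\br_{u(t)})\circ\phi_a=\sH(\br_{u(t)}\circ\phi_a)$.
The map $(t,a)\mapsto\br_{u(t)}\circ\phi_a\in C^2(\Sigma)$ has $k$
derivatives bounded in terms of $\|u\|_{C^{k+2}}$. Cauchy's estimates bound
all derivatives of $\sH$ on the ball with half the radius of $\mathcal U$.
The chain rule at $a=0$ therefore bounds $\sH(\br_{u(t)})$ in
$C^k(I\times\Sigma)$. The other factor in $\cM$ is a smooth function of $x$,
$u$ and $\nabla u$.
\end{proof}

\subsection{The Linearization}
In the rest of this section, $\cC$ is a regular cone with $H_\cC=0$ on
$\Sigma$. Thus $\cM(0)=0$.

\begin{lemma}\label{lem:fred}
The operator $L=D\cM(0)\colon C^{1,\beta}(\Sigma)\to C^{0,\alpha}(\Sigma)$
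is Fredholm of index zero and symmetric in $L^2(\Sigma)$.
\end{lemma}

\begin{proof}
Symmetry holds because $L$ represents $D^2\cF(0)$. For the Fredholm property
we may assume $m\ge1$. Since $\sH(\id)=0$, we have $Lv=D\sH(\id)[v\nu]$.
By \eqref{eq:kbounds} and Cauchy's estimate, we may differentiate under the
integral. Let a dot denote the derivative at $\id$ in the direction $v\nu$.
From \eqref{eq:orth} and the definition of $\bn_{\br}$ we obtain
$\dot\bn=-\nabla v+v(h\nu-\id)$ with $h=\dv_\Sigma\nu$. Put
$A_v(x,y)=v(y)-v(x)-(y-x)\cdot\nabla v(y)$. Then
\begin{align*}
 \dot N&=A_v+v(x)\bigl(1-\nu(x)\cdot\nu(y)\bigr)
        +v(y)\,(y-x)\cdot\bigl(h(y)\nu(y)-y\bigr),\\
 \dot q&=2v(y)\,(y-x)\cdot\nu(y)-2v(x)\,(y-x)\cdot\nu(x).
\end{align*}
The displayed coefficients of $v(x)$ and $v(y)$, and also $N_{\id}$, are
smooth and vanish to second order on the diagonal. By
Lemma~\ref{lem:kernel},
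\[
 L=\frac{2a_0}{s}L_0+K,\qquad
 L_0v(x)=\int_\Sigma\frac{A_v(x,y)}{|x-y|^{m+1+s}}\dd S_y,
\]
where the integrand of $Kv$ satisfies \eqref{eq:kbounds} with $1-s$ in place
of $\alpha$ and with constant $C\|v\|_{C^1}$. Here the term $A_vR_2$ is
estimated by means of $|A_v|+|x-y||\nabla_xA_v|\le C\|v\|_{C^1}|x-y|$.
Step B above shows that $K\colon C^1\to C^{0,1-s}\subset C^{0,\alpha}$ is
bounded. Hence $K$ is compact on $C^{1,\beta}$.

For smooth $v$, the three terms of $A_v$ split $L_0v$ into finite part
integrals. In local coordinates their kernels have complete expansions into
homogeneous functions of noninteger degrees. Such operators are classical
pseudodifferential operators, and the principal symbol is the Fourier
transform of the leading homogeneous term \cite[Section 7.1]{HW}. Let
\[
 p(\xi)=\int_{\R^m}\frac{\cos(\xi\cdot w)-1}{|w|^{m+1+s}}\dd w
 =-c|\xi|^{1+s},\qquad c>0.
\]
The term $v(y)$ contributes $p(\xi)$, the gradient term contributes
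$-\xi\cdot\nabla p(\xi)$, and the term $v(x)$ is a multiplication operator.
So $L_0$ has order $1+s$ and principal symbol $sc|\xi|^{1+s}$, and
$L_0-sc(1-\Delta_\Sigma)^{(1+s)/2}$ has order $s$. An operator of order $d$
maps the H\"older--Zygmund space $C_*^{\tau+d}$ to $C_*^\tau$
\cite[Chapter 13, Section 8]{Tay}. Since $C^{1,\beta}=C_*^{1+s+\alpha}$, it
follows that $L_0$ is an isomorphism plus a compact operator. The integral
and the pseudodifferential operator agree on all of $C^{1,\beta}$, by smooth
approximation in $C^{1,\beta'}$ with $s<\beta'<\beta$.
\end{proof}

\subsection{The {\L}ojasiewicz--Simon Inequality}
\begin{theorem}\label{thm:LS}
There are $\vartheta\in(0,1]$ and $C>0$ such that, for all sufficiently
small $u\in C^{1,\beta}(\Sigma;\R)$,
\[
 |\cF(u)-\cF(0)|\le C\|\cM(u)\|_{C^{0,\alpha}}^{1+\vartheta}.
\]
\end{theorem}

\begin{proof}
We use the reduction of \cite{Sim83,Sim96}. Let $P$ be the
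$L^2$-orthogonal projection onto $\ker L$. The range of $L$ is orthogonal to
$\ker L$, so $L+P$ is injective, and by Lemma~\ref{lem:fred} it is an
isomorphism. By Corollary~\ref{cor:M} and the analytic inverse function
theorem, $\cM+P$ has a real analytic local inverse
$\Xi\colon C^{0,\alpha}\to C^{1,\beta}$. Thus $f=\cF\circ\Xi|_{\ker L}$ is
real analytic in finitely many variables. The gradient inequality of
{\L}ojasiewicz \cite{Loj} gives $|f-f(0)|\le C|\nabla f|^{1+\vartheta}$ near
zero for some $\vartheta\in(0,1]$.

Let $M=\|\cM(u)\|_{C^{0,\alpha}}$ and $u_*=\Xi(Pu)$. As $u=\Xi(\cM(u)+Pu)$,
we have $\|u-u_*\|_{C^{1,\beta}}\le CM$. Hence
$\|\cM\|_{C^{0,\alpha}}\le CM$ on the segment from $u$ to $u_*$. By
\eqref{eq:grad},
\[
 |\cF(u)-f(Pu)|\le CM^2,\qquad
 |\nabla f(Pu)|\le C\|\cM(u_*)\|_{C^{0,\alpha}}\le CM.
\]
Since $f(0)=\cF(0)$, the assertion follows.
\end{proof}

\section{Application to the Uniqueness of Tangent Cones}\label{sec:cones}
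\subsection{Setting and Main Result}
We treat two cases together. \emph{At the origin}, $O=B_1\setminus\{0\}$ and
$t_\infty=-\infty$. \emph{At infinity}, $O=\R^n\setminus\overline{B_1}$ and
$t_\infty=+\infty$. We write $r=e^t$ and consider only times $t$ near
$t_\infty$. A \emph{tangent cone} of $E$ is an $L^1_\loc(\R^n)$-limit of
$e^{-t_k}E$ with $t_k\to t_\infty$.

\begin{assumption}\label{ass}
The set $E$ is stationary in $O$, and the following hold.
\begin{enumerate}
\item[(i)] $E$ is minimizing in $O$, or $E$ is of class $C^2$ in $O$.
\item[(ii)] $\Per(E;B_{2r}\setminus\overline{B_r})=O(r^{n-s})$ as
$\log r\to t_\infty$.
\end{enumerate}
\end{assumption}

\begin{remark}\label{rem:auto}
Condition (ii) holds for every minimizing set, as one sees by removing the
annulus from $E$. At the origin it also holds for every set that is
stationary in $B_1$, by Proposition~\ref{prop:stat}(i) and (iii).
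\end{remark}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $s\in(0,1)$, let Assumption~\ref{ass} hold, and suppose that
one tangent cone $\cC$ of $E$ is regular. Then $\cC$ is the only tangent
cone. Moreover, there are $\lambda>0$ and a smooth function $u$ such that,
for all $t$ near $t_\infty$ and all $k$,
\begin{equation}\label{eq:rate}
 E\cap\partial B_{e^t}=e^t\,\Omega_{u(t)},\qquad
 \|u\|_{C^k([t-1,t+1]\times\Sigma)}\le C_k|t|^{-\lambda}.
\end{equation}
\end{theorem}

The rest of this section proves the theorem, and its hypotheses are in force
throughout.

\subsection{Cylindrical Coordinates}
Let $\Sp_+=\Sp^n\cap\{z>0\}$. From now on $z$ denotes the height function on
$\Sp_+$, and $\nabla$ and $\dv$ act on $\Sp_+$. Put
\[
 \mathrm d\mu=z^{1-s}\dd S,\qquad
 \cE(f)=\int_{\Sp_+}|\nabla f|^2\dd\mu,\qquad
 \Delta_\mu f=z^{s-1}\dv(z^{1-s}\nabla f).
\]
Functions in $H^1(\mu)$ have traces on the equator $\Sp^{n-1}$, and those
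with zero trace form the closure $H^1_0(\mu)$ of $C_c^\infty(\Sp_+)$.

Write $U(t,\omega)=U_E(e^t\omega)$ and $D(t)=\int_{\Sp_+}U_t^2\dd\mu$. The
energy of the extension becomes $\int e^{bt}(D+\cE(U))\dd t$, and
\eqref{eq:CS} becomes
\begin{equation}\label{eq:cyl}
 U_{tt}+bU_t+\Delta_\mu U=0\qquad\text{in }\R\times\Sp_+.
\end{equation}
Assumption~\ref{ass}(ii), Proposition~\ref{prop:stat}(i), and interior
estimates away from the equator give
\begin{equation}\label{eq:bdd}
 \int_{t-3}^{t+3}\bigl(D+\cE(U)\bigr)\le C.
\end{equation}
We also note that
\begin{equation}\label{eq:length}
 \|U(t_2)-U(t_1)\|_{L^2(\mu)}\le\int_{t_1}^{t_2}\sqrt{D}\dd t,
 \qquad t_1<t_2.
\end{equation}
The next lemma is the monotonicity formula in these coordinates.

\begin{lemma}\label{lem:mono}
The function $\Psi(t)=\cE(U(t))-D(t)$ has a locally absolutely continuous
representative with $\Psi'=2bD$. It has a finite limit $\Psi_\infty$ at
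$t_\infty$. In particular, $D$ is integrable near $t_\infty$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:stat}(ii) to the field $e^{-bt}\xi(t)\partial_t$,
where $\xi$ is a test function. This gives
\[
 0=\int\bigl[\xi'(D+\cE(U))-2(\xi'-b\xi)D\bigr]\dd t
  =\int(\xi'\Psi+2b\xi D)\dd t.
\]
So $\Psi$ is monotone, and it is bounded by \eqref{eq:bdd}.
\end{proof}

By Assumption~\ref{ass}(ii) and the compact embedding of $H^{s/2}$ into
$L^1$ on annuli, every sequence $e^{-t_k}E$ with $t_k\to t_\infty$ has a
convergent subsequence. By \eqref{eq:length} and Lemma~\ref{lem:mono}, the
extension of the limit does not depend on $t$, so the limit is indeed a
cone. It is stationary in $\R^n\setminus\{0\}$ by
Proposition~\ref{prop:stat}(iv). Hence Section~\ref{sec:hol} applies to
$\cC$.

For small real $u$, let $W_u$ be the restriction of $U_{\cC_u}$ to $\Sp_+$.

\begin{lemma}\label{lem:W}
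We have $W_u\in H^1(\mu)$ and $\cE(W_u)=c_*\cF(u)$. Moreover,
$\int\nabla W_u\cdot\nabla Z\dd\mu=0$ for all $Z\in H^1_0(\mu)$. Thus $W_u$
minimizes $\cE$ among the functions with trace $\chi_{\Omega_u}$.
\end{lemma}

\begin{proof}
Extend $g\in C^\infty(\Sp^{n-1})$ homogeneously of degree zero. Then $U_g$ is
homogeneous of degree zero, so $\Delta_\mu U_g=0$. Green's formula and
\eqref{eq:CS} give
\[
 \cE(U_g)=c_*\iint g(x)(g(x)-g(y))\,\kappa_1(|x-y|^2)
 =\frac{c_*}2\iint(g(x)-g(y))^2\kappa_1(|x-y|^2),
\]
with integrals over $\Sp^{n-1}\times\Sp^{n-1}$. By Lemma~\ref{lem:kernel},
the right side is a bounded quadratic form on $H^{s/2}(\Sp^{n-1})$. This
space contains $\chi_{\Omega_u}$ because $s<1$, and mollification extends
the identity to $g=\chi_{\Omega_u}$. The orthogonality follows from
$\Delta_\mu W_u=0$.
\end{proof}

\subsection{Comparison with the Cones over the Cross-Sections}
Fix $\varepsilon_1>0$ so small that the results of Section~\ref{sec:hol}
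apply to functions of $C^2$-norm at most $\varepsilon_1$. We also require
that $(x,\sigma)\mapsto\cos\sigma\,x+\sin\sigma\,\nu(x)$ is a diffeomorphism
of $\Sigma\times(-4\varepsilon_1,4\varepsilon_1)$ onto its image, and that
$4\varepsilon_1<1$. We call a time $\bar t$ \emph{good} if
\[
 E\cap\partial B_{e^t}=e^t\Omega_{u(t)}\quad\text{for }|t-\bar t|\le3,
 \qquad \|u\|_{C^2([\bar t-3,\bar t+3]\times\Sigma)}\le\varepsilon_1.
\]
At good times, Proposition~\ref{prop:reg}(ii) gives
\begin{equation}\label{eq:Ck}
 \|u\|_{C^k([\bar t-2,\bar t+2]\times\Sigma)}\le C_k\qquad\text{for all }k.
\end{equation}
In this subsection $\bar t$ is good, and all constants are independent of it.
We rescale so that $\bar t=0$, and put
\[
 \sD=\int_{-3}^3D\dd t,\qquad Z(t)=U(t)-W_{u(t)}.
\]
Note that $\sD\le C$ by \eqref{eq:bdd}.

\begin{lemma}\label{lem:energy}
For almost every $|t|\le2$ we have $\cE(U(t))=c_*\cF(u(t))+\cE(Z(t))$.
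Furthermore,
\[
 \int_{-2}^2\cE(Z(t))\dd t\le C\sD.
\]
\end{lemma}

\begin{proof}
For almost every $t$, the function $U(t)$ lies in $H^1(\mu)$ and has trace
$\chi_{\Omega_{u(t)}}$. So $Z(t)\in H^1_0(\mu)$, and the identity follows
from Lemma~\ref{lem:W}.

The function $U_t$ also solves \eqref{eq:cyl}. Cover $[-2,2]\times\Sp_+$ by
balls whose radii are a small fixed multiple of the height of their centres,
such that the doubled balls have bounded overlap. On each doubled ball the
weight is comparable to a constant. Summing Caccioppoli's inequality over
the balls gives
\begin{equation}\label{eq:cacc}
 \int_{-2}^2\int_{\Sp_+}z^2U_{tt}^2\dd\mu\dd t\le C\sD.
\end{equation}
In particular $z(U_{tt}+bU_t)\in L^2(\mu)$ for almost every $t$. For such
$t$, Hardy's inequality \eqref{eq:hardy} and density allow us to test
\eqref{eq:cyl} with $Z(t)$. By Lemma~\ref{lem:W},
\[
 \cE(Z)=\int\nabla U\cdot\nabla Z\dd\mu=\int(U_{tt}+bU_t)Z\dd\mu
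 \le\frac2s\,\|z(U_{tt}+bU_t)\|_{L^2(\mu)}\,\cE(Z)^{1/2}.
\]
Divide by $\cE(Z)^{1/2}$, square, integrate in $t$, and use \eqref{eq:cacc}.
\end{proof}

\begin{lemma}\label{lem:curv}
For every $\eta\in(0,1)$ there is $C_\eta$ such that
\[
 \sup_{|t|\le1}\|\cM(u(t))\|_{C^{0,\alpha}}\le C_\eta\,\sD^{(1-\eta)/2}.
\]
\end{lemma}

\begin{proof}
We first bound $G(t,x)=e^{bt}\cM(u(t))(x)$ as a distribution and then
interpolate.

\step{A}{The curvature as an inner variation}
Let $v\in C_c^\infty((-2,2)\times\Sigma;\R)$. Near $\Sigma$, use on the
closed hemisphere the coordinates
\[
 (x,\sigma,z)\mapsto
 \bigl(\sqrt{1-z^2}\,(\cos\sigma\,x+\sin\sigma\,\nu(x)),\,z\bigr).
\]
Choose $\zeta\in C_c^\infty(-4\varepsilon_1,4\varepsilon_1)$ equal to one on
$[-2\varepsilon_1,2\varepsilon_1]$, and set
$X=v(t,x)\zeta(\sigma)\zeta(z)\partial_\sigma$. Then
$\|X\|_{C^1}\le C\|v\|_{C^1}$. For fixed $t$, the flow $\phi_\tau$ of $X$
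preserves $z$ and maps $\Omega_{u(t)}$ to $\Omega_{u(t)+\tau v(t)}$ for small
$\tau$. For $f\in H^1(\mu)$, a change of variables gives
\[
 Q_t(f):=\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}\cE(f\circ\phi_\tau^{-1})
 =\int\bigl(|\nabla f|^2\dv X-2\,\nabla X[\nabla f,\nabla f]\bigr)\dd\mu.
\]
By Lemma~\ref{lem:W},
$c_*\cF(u(t)+\tau v(t))\le\cE(W_{u(t)}\circ\phi_\tau^{-1})$ for both signs of
$\tau$, with equality at $\tau=0$. So the derivatives at zero agree:
\begin{equation}\label{eq:Q}
 c_*\int_\Sigma\cM(u(t))\,v(t)\dd S=Q_t(W_{u(t)}).
\end{equation}

\step{B}{A weak estimate}
Regard $X$ as a field on the cylinder. Proposition~\ref{prop:stat}(ii) gives
\[
 \int e^{bt}Q_t(U(t))\dd t
 =\iint e^{bt}\bigl(2U_t\,\partial_tX\cdot\nabla U-U_t^2\dv X\bigr)\dd\mu\dd t.
\]
By \eqref{eq:bdd}, the right side has modulus at most
$C\|v\|_{C^1}\sD^{1/2}$. Since $Q_t$ is quadratic and
$\cE(W_{u(t)})\le\cE(U(t))$,
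\[
 |Q_t(U(t))-Q_t(W_{u(t)})|\le C\|v\|_{C^1}\,\cE(Z(t))^{1/2}\,\cE(U(t))^{1/2}.
\]
Combining these bounds with \eqref{eq:Q}, \eqref{eq:bdd} and
Lemma~\ref{lem:energy}, we obtain
\begin{equation}\label{eq:weakG}
 \Bigl|\int_{-2}^2\int_\Sigma G\,v\dd S\dd t\Bigr|\le C\|v\|_{C^1}\sD^{1/2}.
\end{equation}

\step{C}{Interpolation}
Let $g$ be the product of $G$ with a cutoff function in $C_c^\infty(-2,2)$
that equals one on $[-1,1]$. We view $g$ as a function on the closed
manifold $(\R/4\mathbb Z)\times\Sigma$, on which $H^n$ embeds into $C^1$. By
\eqref{eq:weakG}, $\|g\|_{H^{-n}}\le C\sD^{1/2}$. By \eqref{eq:Ck} and
Corollary~\ref{cor:M}, $\|g\|_{H^k}\le C_k$ for all $k$. For $k\ge2n/\eta$,
\[
 \|g\|_{C^1}\le C\|g\|_{H^n}
 \le C\|g\|_{H^{-n}}^{1-\eta}\|g\|_{H^k}^{\eta}
 \le C_\eta\,\sD^{(1-\eta)/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:key}
Let $\frac12<\gamma<\frac{1+\vartheta}2$, with $\vartheta$ from
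Theorem~\ref{thm:LS}. There is $C$ such that, at every good time $\bar t$,
\[
 \sup_{|t-\bar t|\le3}|\Psi(t)-c_*\cF(0)|
 \le C\Bigl(\int_{\bar t-3}^{\bar t+3}D\dd t\Bigr)^{\gamma}.
\]
\end{proposition}

\begin{proof}
Choose $\eta$ with $2\gamma=(1+\vartheta)(1-\eta)$. Theorem~\ref{thm:LS} and
Lemma~\ref{lem:curv} give $|\cF(u(t))-\cF(0)|\le C\sD^\gamma$ for $|t|\le1$.
By Lemma~\ref{lem:energy}, $\Psi=c_*\cF(u)+\cE(Z)-D$ almost everywhere, and
therefore
\[
 \int_{-1}^1|\Psi-c_*\cF(0)|\dd t\le C(\sD^\gamma+\sD).
\]
The oscillation of $\Psi$ on $[-3,3]$ is $2b\sD$, and $\sD\le C\sD^\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $d(t)=\|U(t)-W_0\|_{L^2(\mu)}$. Since $\cC$ is a tangent cone, $d$ tends
to zero along a sequence of times converging to $t_\infty$.

\step{A}{Times at which $d$ is small are good}
We claim that there is $\delta>0$ such that every $t$ near $t_\infty$ with
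$d(t)\le\delta$ is good. Otherwise there are times $t_k\to t_\infty$ that
are not good and satisfy $d(t_k)\to0$. By \eqref{eq:length} and
Lemma~\ref{lem:mono}, $d(t_k+\tau)\to0$ for every $\tau$. So every limit of
$e^{-t_k}E$ has the extension $U_\cC$, which means that $e^{-t_k}E\to\cC$.
Lemma~\ref{lem:smooth}, applied in a fixed large annulus, shows that $t_k$ is
good for large $k$. This is a contradiction.

In particular there are good times arbitrarily near $t_\infty$, and
Proposition~\ref{prop:key} gives $\Psi_\infty=c_*\cF(0)$.

\step{B}{Finite length}
Let $t_0$ be chosen below, and let $t_j=t_0\pm6j$ with the sign of
$t_\infty$. Let $I_j$ be the interval between $t_j$ and $t_{j+1}$, and put
$e_j=|\Psi(t_j)-\Psi_\infty|$. By Lemma~\ref{lem:mono},
\[
 e_j-e_{j+1}=2b\int_{I_j}D,\qquad\text{hence}\qquad
 \int_{I_j}\sqrt D\le\bigl(3(e_j-e_{j+1})/b\bigr)^{1/2}.
\]
Suppose that the midpoint of $I_j$ is good. Then
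Proposition~\ref{prop:key} gives
\begin{equation}\label{eq:disc}
 e_j^{1/\gamma}\le C(e_j-e_{j+1}).
\end{equation}
Put $p=1-1/(2\gamma)\in(0,1)$. If $e_j>0$, then \eqref{eq:disc} and the
concavity of $e\mapsto e^p$ yield
\begin{equation}\label{eq:tele}
 \int_{I_j}\sqrt D\le C\,e_j^{p-1}(e_j-e_{j+1})\le C_1(e_j^p-e_{j+1}^p).
\end{equation}
If $e_j=0$, the two outer terms vanish.

Now choose $t_0$ from the sequence along which $d\to0$, so near $t_\infty$
that
\[
 d(t_0)+C_1e_0^p+(3e_0/b)^{1/2}\le\delta.
\]
Assume that the midpoints of all $I_i$ with $i<j$ are good. Summing
\eqref{eq:tele} and using \eqref{eq:length}, we find $d\le\delta$ on $I_j$.
By Step A, the midpoint of $I_j$ is good. By induction, \eqref{eq:disc} and
\eqref{eq:tele} hold for all $j$. So $\sqrt D$ is integrable, and $U(t)$
converges in $L^2(\mu)$ as $t\to t_\infty$. The limit must be $W_0$. Hence
$\cC$ is the only tangent cone, and all times near $t_\infty$ are good. The
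corresponding graph functions agree on overlaps and define $u$.

\step{C}{The rate}
Summing \eqref{eq:tele} from $j$ to infinity gives $d\le C_1e_j^p$ on $I_j$.
As long as $e_{j+1}>0$, convexity and \eqref{eq:disc} give
\[
 e_{j+1}^{1-1/\gamma}-e_j^{1-1/\gamma}
 \ge(1/\gamma-1)\,e_j^{-1/\gamma}(e_j-e_{j+1})\ge c>0.
\]
Thus $e_j\le Cj^{-\gamma/(1-\gamma)}$, and $d(t)\le C|t|^{-\lambda_0}$ with
$\lambda_0=(2\gamma-1)/(2-2\gamma)$.

The squared $L^2$-norm of the trace of $U(\tau)-W_0$ is the measure of
$\Omega_{u(\tau)}\triangle\Omega$, which is comparable to
$\|u(\tau)\|_{L^1(\Sigma)}$. Apply the trace inequality \eqref{eq:trace} with
$h=|t|^{-\lambda_0}$, integrate over $|\tau-t|\le1$, and use \eqref{eq:bdd}.
This gives
\[
 \|u\|_{L^1([t-1,t+1]\times\Sigma)}\le C|t|^{-s\lambda_0}.
\]
On this set, $\|u\|_{C^k}\le C\|u\|_{L^1}^{1/2}\|u\|_{C^{k'}}^{1/2}$ for a
sufficiently large $k'=k'(k,n)$. In view of \eqref{eq:Ck}, we obtain
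\eqref{eq:rate} with $\lambda=s\lambda_0/2$.\qed

\begin{remark}\label{rem:int}
If the cone is integrable, in the sense that the function $f$ in the proof
of Theorem~\ref{thm:LS} is constant, then $\vartheta=1$. In this case
$\gamma$ can be taken arbitrarily close to one, and \eqref{eq:rate} holds for
every $\lambda>0$.
\end{remark}

\section{Implications for Singularities and Ends}\label{sec:impl}
We describe three situations in which all tangent cones are regular, so that
Theorem~\ref{thm:main} applies without a hypothesis on the cone.

\subsection{Minimizers in the First Singular Dimension}
Let $n^*(s)\le\infty$ be the smallest dimension in which some minimizing cone
with nonempty boundary is not a half-space. For $n<n^*(s)$ all minimizers
are smooth.

\begin{corollary}
Let $n=n^*(s)<\infty$. A set that is minimizing in an open set has a unique
tangent cone at each of its boundary points in that set. A set that is
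minimizing in $\R^n$ has a unique tangent cone at infinity. The densities
$\Theta_\cC(0,1)$ of the minimizing cones in $\R^n$ form a finite set.
\end{corollary}

\begin{proof}
At a boundary point other than the vertex, every blow-up of a minimizing
cone is the product of a line and a minimizing cone in $\R^{n-1}$
\cite[Section 10]{CRS}. It is therefore a half-space. By
Proposition~\ref{prop:reg}, all minimizing cones in $\R^n$ are regular.
Limits of minimizing sets are minimizing \cite[Theorem 3.3]{CRS}, so
Theorem~\ref{thm:main} and Remark~\ref{rem:auto} give uniqueness.

Suppose that there are minimizing cones $\cC_k$ with pairwise distinct
densities. A subsequence converges to a minimizing, hence regular, cone
$\cC$. By Lemma~\ref{lem:smooth}, $\cC_k=\cC_{u_k}$ with $u_k\to0$ smoothly.
As $\cM(u_k)=0$, Theorem~\ref{thm:LS} gives $\cF(u_k)=\cF(0)$ for large $k$.
But $\Theta_{\cC_k}(0,1)=c_*\cF(u_k)/b$ by Lemma~\ref{lem:W}, a
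contradiction.
\end{proof}

\subsection{Stationary Curves in the Plane}
\begin{corollary}
Let $n=2$ and let Assumption~\ref{ass} hold, at the origin or at infinity.
Then the tangent cone is unique and is a finite union of sectors, and
\eqref{eq:rate} holds.
\end{corollary}

\begin{proof}
It suffices to show that a tangent cone $\cC$ has finitely many boundary
rays. Otherwise, points $x_k\in\partial\cC\cap\Sp^1$ converge to a point
$x\ne x_k$. By Proposition~\ref{prop:stat}, a subsequence of
$(\cC-x)/|x_k-x|$ converges to a cone $\cC'$. The dilation invariance of
$\cC$ makes $\cC'$ invariant under translations parallel to $x$. Hence
$\partial\cC'\subset\R x$. On the other hand, by Hausdorff convergence of the
boundaries, $\partial\cC'$ contains a limit of $(x_k-x)/|x_k-x|$. This is a
unit vector orthogonal to $x$, a contradiction.
\end{proof}

\subsection{Surfaces with a Scale-Invariant Curvature Bound}
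\begin{corollary}
Let $O$ be as in Section~\ref{sec:cones} and let $E$ be stationary and of
class $C^2$ in $O$. Suppose that $\varrho_E(x)\ge c|x|$ for some $c>0$ and
all $x\in\partial E$ with $\log|x|$ near $t_\infty$. Then $E$ has a unique
tangent cone, this cone is regular, and \eqref{eq:rate} holds.
\end{corollary}

\begin{proof}
In a fixed annulus, the boundaries of the sets $e^{-t}E$ are covered by a
bounded number of uniformly $C^2$ graphs. This gives
Assumption~\ref{ass}(ii). By Proposition~\ref{prop:reg}(ii) and the
Arzel\`a--Ascoli theorem, every tangent cone is regular.
\end{proof}

\section{Conclusion and Outlook}\label{sec:concl}
We have shown that a regular tangent cone of a nonlocal minimal surface is
unique, for every order and in every dimension. Complex deformations of the
cross-section supplied the {\L}ojasiewicz--Simon inequality. The comparison
on the hemisphere then turned it into a decay estimate for the monotone
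quantity.

Three questions are not settled here. For integrable cones one expects
convergence at a power of $r$, as in \cite{AA}, whereas
Remark~\ref{rem:int} gives only every negative power of $|\log r|$. Cones
with singular cross-sections are not covered. Finally,
Assumption~\ref{ass}(i) is used only to obtain the smooth convergence in
Lemma~\ref{lem:smooth}. Theorem~\ref{thm:main} therefore extends to any
class of stationary sets for which Proposition~\ref{prop:reg}(i) holds, and
in view of \cite{Flat} we expect that this assumption can be dropped.

\appendix
\section{Auxiliary Results}\label{app}
\begin{lemma}
For $Z\in H^1_0(\mu)$, $f\in H^1(\mu)$ and $0<h\le1/2$,
\begin{gather}
 \|Z/z\|_{L^2(\mu)}\le\frac2s\,\cE(Z)^{1/2},\label{eq:hardy}\\
 \|f\|_{L^2(\Sp^{n-1})}^2
 \le C\bigl(h^{s-2}\|f\|_{L^2(\mu)}^2+h^s\cE(f)\bigr).\label{eq:trace}
\end{gather}
\end{lemma}

\begin{proof}
By density we may take $Z\in C_c^\infty(\Sp_+)$ and $f$ smooth up to the
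equator. A computation gives $\Delta_\mu z^a=a(a-s)z^{a-2}-a(a+b)z^a$. So
$w=z^{s/2}$ satisfies $-\Delta_\mu w\ge\frac{s^2}4z^{-2}w$. Testing with
$Z^2/w$ yields
\[
 \frac{s^2}4\int\frac{Z^2}{z^2}\dd\mu
 \le\int\Bigl(2\frac Zw\,\nabla Z\cdot\nabla w
      -\frac{Z^2}{w^2}|\nabla w|^2\Bigr)\dd\mu\le\cE(Z).
\]
Along a meridian and for $z\le h$, the Cauchy--Schwarz inequality gives
\[
 |f(0)|^2\le2|f(z)|^2+\frac{2h^s}s\int_0^hy^{1-s}|f'(y)|^2\dd y.
\]
Average over $z\in(h/2,h)$ and integrate over the equator to get
\eqref{eq:trace}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
It suffices to bound $\varrho_{E_k}$ from below on compact subsets of $O$,
uniformly for large $k$. Indeed, $\partial E_k$ is then a single graph in
balls of a fixed size, with uniform bounds on all derivatives by
Proposition~\ref{prop:reg}(ii). The assertion follows from Hausdorff
convergence and the Arzel\`a--Ascoli theorem.

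For minimizing sets, the lower bound follows from Hausdorff convergence, the
smoothness of $\partial E$, and Proposition~\ref{prop:reg}(i).

For sets of class $C^2$ we adapt the blow-up argument of White \cite{Whi}.
Suppose that, along a subsequence, $x_k\in\partial E_k$ converge to $x\in O$
and $\varrho_{E_k}(x_k)\to0$. Then $x\in\partial E$. Put
$L_k=\varrho_{E_k}(x_k)^{-1/2}$. Starting from $y=x_k$, and as long as this
is possible, replace $y$ by a point of $\partial E_k$ within distance
$L_k\varrho_{E_k}(y)$ at which the regularity scale is less than
$\varrho_{E_k}(y)/2$. The total displacement is at most $2/L_k$. The process
stops, since for fixed $k$ the regularity scale is locally bounded below. We
obtain $y_k\to x$ and $r_k=\varrho_{E_k}(y_k)\to0$ such that
$F_k=(E_k-y_k)/r_k$ satisfies
\[
 \varrho_{F_k}(0)=1,\qquad
 \varrho_{F_k}\ge\tfrac12\quad\text{on }\partial F_k\cap B_{L_k}.
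\]
By Propositions~\ref{prop:reg}(ii) and \ref{prop:stat}(iv), a subsequence
converges locally smoothly to a smooth set $F$ that is stationary in $\R^n$,
with $0\in\partial F$.

Let $\Theta_*$ be the value of $\Theta$ at a boundary point of a half-space.
Applying Proposition~\ref{prop:stat}(iv) to blow-ups at smooth points gives
$\Theta_F(0,0+)=\Theta_E(x,0+)=\Theta_*$. For $R>0$ and small $r'<r$,
monotonicity and the inclusion $B^+_{r'}(y_k)\subset B^+_r(x)$ for large $k$
give
\[
 \Theta_*\le\Theta_F(0,R)=\lim_k\Theta_{E_k}(y_k,Rr_k)
 \le\limsup_k\Theta_{E_k}(y_k,r')\le(r/r')^{b}\,\Theta_E(x,r).
\]
Let $r'\to r$ and then $r\to0$. We find that $\Theta_F(0,\cdot)$ is constant,
so $F$ is a cone. Being smooth at its vertex, it is a half-space. Smooth
convergence now forces $\varrho_{F_k}(0)\to\infty$, which contradicts
$\varrho_{F_k}(0)=1$.
\end{proof}

\end{document}
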